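# The Riemann–Hilbert correspondence for regular holonomic logarithmic D-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** A. Ogus classified coherent sheaves with an integrable logarithmic connection by graded sheaves on the Kato–Nakayama space. C. Koppensteiner and M. Talpo conjectured that this classification extends to regular holonomic logarithmic $\mathcal D$-modules. We formulate and prove this extension, for derived categories and for perverse sheaves, on every smooth idealized log analytic space.

## Introduction and statement of the main results

Let $X$ be a smooth idealized log analytic space over $\mathbb C$, fine and saturated, and let $n$ be the rank of its sheaf $\Omega^1_X$ of logarithmic forms. The basic example is a complex manifold with a normal crossing divisor, but toric singularities and thickened strata are allowed. Let $\mathcal D_X$ be the ring of logarithmic differential operators and $\tau:X_{\log}\to X$ the Kato–Nakayama space. This space carries a sheaf of groups $\Lambda$ and $\Lambda$-graded rings $\mathbb C^{\log}\subset\widetilde{\mathcal O}^{\log}$ [Og]. To a $\mathcal D_X$-module $M$ one attaches the complex of graded $\mathbb C^{\log}$-modules
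$$(\star)\qquad \widetilde{\mathrm{DR}}(M)=\widetilde{\mathcal O}^{\log}\otimes_{\tau^{-1}\mathcal O_X}\tau^{-1}(\Omega^\bullet_X\otimes M).$$

For the trivial log structure, M. Kashiwara [Ka] and Z. Mebkhout [Me] proved that $(\star)$ identifies regular holonomic complexes with constructible complexes. For general $X$, A. Ogus [Og] proved that $(\star)$ classifies the $\mathcal O_X$-coherent modules. This extended work of P. Deligne [De] and of K. Kato and C. Nakayama [KN].

C. Koppensteiner and M. Talpo [KT] introduced holonomic $\mathcal D_X$-modules and conjectured a correspondence containing both theorems. Finding the notions of regularity, constructibility and perversity was part of their problem. C. Koppensteiner [Ko] then showed that, on holonomic modules, $(\star)$ has finitely generated stalks and commutes with duality.

In the normal crossing case, L. Wu and P. Zhou [WZ] and L. Wu [W1] studied the ungraded de Rham complex of a lattice. Nearby cycles in several variables are treated in [S2], [Ma], [W2] and [W3]. To our knowledge, neither full faithfulness of $(\star)$ nor a description of its image was known beyond the two theorems above.

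Our notions are made precise in Section 1. As in [KT], a coherent module is *holonomic* if, over each log stratum $S$, its characteristic variety has dimension at most $\dim S$. We call it *regular* if its restriction to the closure of each stratum, localized along the boundary, is regular holonomic in the classical sense. Regular modules turn out to be holonomic. A complex of graded $\mathbb C^{\log}$-modules is *constructible* if:

1. it is locally constant along a complex stratification, with monodromy prescribed by the degree;
2. its stalks are finitely generated;
3. inverting a monomial amounts to taking the direct image from the open set where that monomial is invertible.

It is *perverse* if each graded piece is perverse on each log stratum. Write $D^b_{rh}(\mathcal D_X)$ and $D^b_c(\mathbb C^{\log})$ for the resulting derived categories. Let $E(F,G)$ be the complex of sheaves on $X$ of derived morphisms of degree $0$ from $F$ to $G$.

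**Theorem 1.** *Let $M,N\in D^b_{rh}(\mathcal D_X)$.*

*(a) The complex $\widetilde{\mathrm{DR}}(M)$ is constructible.*

*(b) It is perverse if and only if $M$ is concentrated in degree $0$.*

*(c) The natural map $c(M,N):R\mathcal Hom_{\mathcal D_X}(M,N)\to E(\widetilde{\mathrm{DR}}M,\widetilde{\mathrm{DR}}N)$ is an isomorphism.*

**Theorem 2.** *Every constructible complex is isomorphic to $\widetilde{\mathrm{DR}}(M)$ for some $M\in D^b_{rh}(\mathcal D_X)$. Hence*
$$\widetilde{\mathrm{DR}}:D^b_{rh}(\mathcal D_X)\longrightarrow D^b_c(\mathbb C^{\log})$$
*is an equivalence, and it identifies regular holonomic modules with perverse complexes.*

The main difficulty is that a holonomic module on an open stratum may have no holonomic extension [KT]. The module supported on the diagonal of $(\mathbb C^*)^2\subset\mathbb C^2$ is an example. Our definition of constructibility imposes no condition on microsupports, so the required transversality has to be deduced from conditions 1–3. This is Lemma 3.1. We work in the analytic category throughout.

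Section 1 contains the definitions and some properties of lattices. Theorem 1 is proved in Section 2 and Theorem 2 in Section 3.

## 1. Background and preparatory results

### 1.1. Charts

Each point $o$ has a neighbourhood of the following form, which we call a *chart* and shrink freely. Let $P$ be a sharp toric monoid with generators $p_1,\dots,p_r$, let $K$ be a proper ideal of $P$, and put $R=\mathbb C[P]/(K)$. The generators embed $\mathbb C^m\times\operatorname{Spec}R$ in $\mathbb C^{m+r}$, with coordinates $(y,z)$. The chart $X$ is its intersection with a polydisc $Z$ centred at $o=0$.

For $p\in P$, let $\chi^p$ be the corresponding function, $U_p=\{\chi^p\ne0\}$, and $M(*p)=M[\chi^{-p}]$. Put $\Lambda_P=\mathbb C\otimes P^{\rm gp}$.

The ring $\mathcal D_X$ is generated over $\mathcal O_X$ by the $\partial_{y_i}$ and by commuting operators $\theta_v$, for $v\in\Lambda_P^*$, with $[\theta_v,\chi^p]=v(p)\chi^p$. For $\lambda\in\Lambda_P$, the *twist* $M(\lambda)$ is $M$ with $\theta_v$ replaced by $\theta_v+v(\lambda)$. Multiplication by $\chi^p$ is a morphism $M\to M(-p)$, and $M(*p)=\varinjlim_a M(-ap)$. We write $\mathrm{DR}(M)=\Omega_X^\bullet\otimes M$, placed in degrees $0,\dots,n$.

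By a *face* we mean a face $Q$ of $P$ disjoint from $K$. It determines:

- the ideal $I=I_Q$ generated by the $\chi^p$ with $p\notin Q$, and the subspace $X_Q$ defined by $I$, viewed as a chart with monoid $Q$ and empty ideal;
- the log stratum $S=S_Q=X_Q\cap U_q$, where $q$ is an element of the relative interior of $Q$;
- the cone $\sigma_Q$ of linear forms nonnegative on $P$ and zero on $Q$, in whose relative interior we choose an integral form $w$;
- the quotient $\Lambda_{P/Q}=\Lambda_P/\Lambda_Q$, with projection $\lambda\mapsto\bar\lambda$, and its dual $\mathfrak t$.

After choosing a splitting, $\mathcal D_X/I\mathcal D_X=\mathcal D_{X_Q}[\theta_{\mathfrak t}]$, with $\theta_{\mathfrak t}$ central. We regard $\mathcal D_{X_Q}$-modules as $\mathcal D_X$-modules killed by $I$ and $\theta_{\mathfrak t}$.

The Rees ring of $I\mathcal D_X$ has noetherian stalks, so the Artin–Rees lemma applies. We shall also use two elementary facts. The second comes from a graded free resolution of $R/I$.

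(1) $I^aM/I^{a+1}M$ is a quotient of a finite sum of modules $(M/IM)(p)$ with $p\in P$ and $w(p)\ge a$.

(2) $\mathcal O_X/I$ has a resolution by finite sums of modules $\mathcal O_X(p)$ with $p\in P$.

### 1.2. Ordinary $\mathcal D$-modules and lattices

We use the classical correspondence [Ka], [Me] in the following form; see also [Bj]. On a complex manifold, the de Rham functor is a t-exact equivalence from regular holonomic complexes to constructible complexes with the perverse t-structure. It preserves $R\mathcal Hom$, is Verdier dual to the solution functor, and transforms algebraic localization and local cohomology into their topological versions.

On a chart, identify left and right modules by $\theta_v\mapsto-\theta_v$ and $\partial_y\mapsto-\partial_y$. Let $\mathcal D_Z$ be the ring of *ordinary* differential operators on $Z$, and put
$$\Phi M=M\otimes^L_{\mathcal D_X}(\mathcal O_X\otimes_{\mathcal O_Z}\mathcal D_Z).$$
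This is a Koszul complex on $M\otimes_{\mathcal O_Z}\mathcal D_Z$, in degrees $-n,\dots,0$. The functor $\Phi$ preserves coherence and commutes with filtered colimits and with $(*p)$. The functor $H^0\Phi$ is right exact. The perverse de Rham complex of $\Phi M$ is $\mathrm{DR}(M)[n]$.

Let $i:Z_Q\to Z$ be the subspace on which $z_l=0$ for $p_l\notin Q$, and let $\Phi_Q$ be the functor $\Phi$ for $X_Q\subset Z_Q$. If a power of $I$ kills $M$, then
$$\Phi M\simeq i_+\Phi_Q\,\mathrm{Kos}(\theta_{\mathfrak t};M).\tag{3}$$
Here the Koszul complex lies in degrees $\le0$, and $M$ is a $\mathcal D_{X_Q}[\theta_{\mathfrak t}]$-module through the coordinate projection $Z\to Z_Q$. Indeed, $\Phi M$ is supported on $Z_Q$, so Kashiwara's equivalence recovers it from its direct image under this projection.

For the rest of this subsection, suppose $K=\emptyset$. Put $p=\sum p_l$, and let $j:U=U_p\to X$ be the open stratum. A $\mathcal D_X(*p)$-module $\mathcal M$ is *regular meromorphic* if $\Phi\mathcal M$, which lies in degree $0$, is regular holonomic. Equivalently, its inverse image on a toric resolution is regular holonomic.

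By Kashiwara's equivalence and the classical correspondence, these modules correspond to the perverse sheaves on $U$ that are constructible for a stratification of $X$. For two such modules,
$$R\mathcal Hom(\mathcal M,\mathcal N)\simeq Rj_*j^{-1}R\mathcal Hom(\mathcal M,\mathcal N).\tag{4}$$
A *lattice* of $\mathcal M$ is a coherent $\mathcal D_X$-submodule $M$ with $M(*p)=\mathcal M$. Lattices exist locally.

We quote two theorems. Let $\mathcal D_Z^{\log}$ be the logarithmic ring along $z_1\cdots z_r=0$, and put $\mathbf 1=(1,\dots,1)$.

**Theorem (C. Sabbah [S1]).** *Let $u$ be a germ of section of a holonomic $\mathcal D_Z$-module. Then $b(s)uz^s\in\mathcal D_Z[s]\,uz^{s+\mathbf 1}$ for some product $b$ of affine forms whose linear parts are nonzero and have nonnegative coefficients.*

A constructive proof of the finiteness step of this theorem, by Gröbner fans, is due to R. Bahloul [Ba].

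**Theorem (V. Ginsburg [Gi]; see also [W1]).** *The characteristic variety of a $\mathcal D_Z^{\log}$-lattice in a localized regular holonomic module is the closure, in the logarithmic cotangent bundle, of its part over $z_1\cdots z_r\neq0$.*

**Lemma 1.1.** *Let $M$ be a lattice of a regular meromorphic module $\mathcal M$.*

*(a) Near any point, $\Phi(M(-ap))\simeq\Phi\mathcal M$ for $a\gg0$.*

*(b) No component of $\mathrm{Ch}(M)$ lies over $X\setminus U$.*

Part (a) is the comparison theorem of [WZ] when the underlying space of $X$ is smooth. We follow their argument.

*Proof.* Put $M^Z=M\otimes_{\mathcal D_X}(\mathcal O_X\otimes_{\mathcal O_Z}\mathcal D^{\log}_Z)$. The transfer module is free over $\mathcal D_X$, on the monomials in $r-\operatorname{rk}P$ Euler fields. Hence $M^Z$ is a lattice of $\Phi\mathcal M$. Its characteristic variety is the inverse image of $\mathrm{Ch}(M)$ under a surjection of vector bundles over $X$. So (b) follows from Ginsburg's theorem.

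We have $\Phi M=\Phi(M^Z)$, and twisting $M$ by $p$ twists $M^Z$ by $\mathbf 1$. For (a) we may therefore assume $X=Z$.

Put $M(s)=M[s]z^s$. In the Koszul complex $\Phi(M(s))$, the operator attached to $z_l\partial_{z_l}$ is, up to sign, monic of degree one in $s_l$. So this complex reduces to the single module $M\otimes\mathbb C[\partial_z]$, which embeds in $(\Phi\mathcal M)[s]z^s$. That module is generated over $\mathcal D_Z[s]$ by finitely many sections $uz^s$. The image of $\Phi(M(s+\mathbf 1))$ is generated by the $uz^{s+\mathbf 1}$.

By Sabbah's theorem the quotient is killed by a polynomial $b$ with $b(-a\mathbf 1)\ne0$ for $a\gg0$. Its derived fibre at $s=-a\mathbf 1$ is the cone of $\Phi(M(-(a-1)p))\to\Phi(M(-ap))$, so this cone vanishes. Pass to the colimit. ∎

### 1.3. Regular modules

We allow arbitrary $K$ again.

**Definition.** A coherent $\mathcal D_X$-module $M$ is *regular* if, in each chart and for each face $Q$, the module $(M/I_QM)(*q)$ is regular meromorphic on $X_Q$.

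The operators $\theta_{\mathfrak t}$ are then endomorphisms of a holonomic module, so locally they satisfy polynomial equations. Changing the chart or the splitting twists the subquotients on which they are scalar by logarithmic connections of rank one. The definition is therefore intrinsic. All $\mathcal O_X$-coherent $\mathcal D_X$-modules are regular, by [De] applied on a toric resolution.

A regular module is *elementary of type $Q$* if it has the form $N_0(-\mu)$, where $N_0$ is a lattice of a regular meromorphic module on $X_Q$.

**Lemma 1.2.** *Regular modules are stable under twists, extensions and coherent subquotients. Near $o$, a regular module $M$ has a finite filtration with elementary quotients. Moreover, $\theta_w$ is annihilated by a nonzero polynomial on $M/IM$.*

*Proof.* Twists, quotients and extensions are immediate. If $M'\subset M$, then $M'/IM'$ is locally a subquotient of some $M/I^bM$, by Artin–Rees. Now use (1).

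Suppose $M_o\neq0$. Choose a monomial ideal $J$ maximal among those killing a nonzero submodule of $M_o$, and let $M'\subset M$ be the submodule killed by $J$. Every monomial outside $J$ is injective on $M'_o$. Hence $J=I_Q$ for a face $Q$, and $M'\subset M'(*q)$. A nonzero common eigenspace of $\theta_{\mathfrak t}$ in $M'$ is elementary. Noetherian induction gives the filtration.

The elementary quotients of $M/I_QM$ have types contained in $Q$, so $\theta_w$ is scalar on each of them. ∎

**Lemma 1.3.** *Suppose $K=\emptyset$, and let $M$ be a lattice of a regular meromorphic module. Over each stratum $S=S_Q$, the varieties $\mathrm{Ch}(M)$ and $\mathrm{Ch}(M/IM)$ coincide.*

*Proof.* We may assume $Q\neq P$. Let $\xi\in\mathrm{Ch}(M)$ lie over $S$. By Lemma 1.1(b), $\xi$ is the limit point of an analytic arc in $\mathrm{Ch}(M)$ lying generically over $U$. The orders of the $\chi^p$ along this arc define a form $w$ in the relative interior of $\sigma_Q$.

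Let $\pi:X'\to X$ be the toric morphism given by $P\subset\{p\in P^{\rm gp}:w(p)\ge0\}$. The space $X'$ is smooth, its boundary is a smooth divisor $Y=\{f=0\}$, and $\pi(Y)\subset S$. We also have $\mathcal D_{X'}=\pi^*\mathcal D_X$.

The quotient $M'$ of $\pi^*M$ by its $f$-torsion is a lattice of a regular meromorphic module. The arc lifts, so $\xi$ lifts to a point $\xi'$ of $\mathrm{Ch}(M')$ over $Y$.

By Lemma 1.1(b), the characteristic cycle of $M'$ meets $f=0$ properly. Since $f$ is injective on $M'$, the intersection is the $(n-1)$-dimensional characteristic cycle of $M'/fM'$. Thus $\xi'\in\mathrm{Ch}(M'/fM')$. Finally, $M'/fM'$ is a quotient of $\pi^*(M/IM)$, so $\xi\in\mathrm{Ch}(M/IM)$. The other inclusion is clear. ∎

**Corollary 1.4.** *Every regular module is holonomic.*

*Proof.* By Lemma 1.2 it suffices to treat a regular lattice $N_0$ on $X_Q$. Over each stratum $S_{Q'}$, the module $N_0/I_{Q'}N_0$ is holonomic in the classical sense. Apply Lemma 1.3. ∎

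### 1.4. Constructible complexes

We recall the objects of [Og] in a chart. Over a point of $S_Q$:

- the fibre of $\tau$ is a torus of dimension $\operatorname{rk}(P/Q)$;
- the stalk of $\Lambda$ is $\Lambda_{P/Q}$;
- the stalk of $\mathbb C^{\log}$ is $\mathbb C[P/Q]/(K)$, with the monomial $t^p$ in degree $-\bar p$.

Each $\lambda\in\Lambda_P$ is a section of $\Lambda$. So a graded module $F$ has pieces $F_\lambda$, which are sheaves on $X_{\log}$.

Let $L_\lambda$ be the local system on $X_{\log}$ spanned by the branches of the formal power $\chi^\lambda$. It is canonically trivial for $\lambda\in P^{\rm gp}$. Define twists by $F(\mu)_\lambda=L_\mu^{-1}\otimes F_{\lambda+\mu}$. Then $t^p:F\to F(-p)$ is an isomorphism over $U_p$. Put
$$F(*p)=\varinjlim_aF(-ap),\qquad \Gamma_\lambda F=R\tau_*\big(F(\lambda)_0\big).$$

We call $F$ *monodromic* if, for all $\lambda$, the cohomology sheaves of $F(\lambda)_0$ are locally constant on each fibre of $\tau$, with locally unipotent monodromy. For a bounded monodromic $F$, the stalk $(\Gamma_\lambda F)_x$ is a Koszul complex of locally nilpotent operators. It vanishes exactly when $F_\lambda$ vanishes on $\tau^{-1}(x)$.

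**Definition.** A bounded complex $F$ of graded $\mathbb C^{\log}$-modules is *constructible* if every point has a chart in which the following hold.

- **(C1)** $F$ is monodromic. There is a finite complex analytic stratification, refining the log stratification, such that all the $H^i(F)_\lambda$ are locally constant on the inverse images of its strata.
- **(C2)** The stalks of the $H^i(F)$ are finitely generated over those of $\mathbb C^{\log}$.
- **(C3)** For all $p\in P$ and $\lambda\in\Lambda_P$, the map $\Gamma_\lambda(F(*p))\to Rj_*j^{-1}\Gamma_\lambda F$ is an isomorphism, where $j:U_p\to X$.

It is *perverse* if moreover $s^{-1}F_\lambda[\dim S]$ is a perverse sheaf for every $\lambda$, every log stratum $S$, and every local section $s$ of $\tau$ over $S$.

Constructible complexes form a triangulated category.

Let $\mathcal O^{\log}$ be the ring of [KN], whose stalks are polynomial rings in logarithms over the stalks of $\mathcal O_X$. Formula $(\star)$ reads
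$$\widetilde{\mathrm{DR}}(M)_\lambda=L_\lambda\otimes\mathcal O^{\log}\otimes_{\tau^{-1}\mathcal O_X}\tau^{-1}\mathrm{DR}(M(\lambda)),$$
with $t^p$ acting through $\chi^p$. It differs from the functor of [Ko] by a shift.

So $\widetilde{\mathrm{DR}}(M)$ is always monodromic, and $\widetilde{\mathrm{DR}}$ commutes with twists and filtered colimits. The group cohomology of $\mathbb Z^k$ acting by translations on $\mathbb C[\ell_1,\dots,\ell_k]$ is $\mathbb C$, in degree $0$. Together with (2), this gives
$$\Gamma_\lambda\widetilde{\mathrm{DR}}(M)\simeq\mathrm{DR}(M(\lambda)),\qquad \widetilde{\mathrm{DR}}(\mathcal O_X/I\otimes^LM)\simeq\mathbb C^{\log}/I\otimes^L\widetilde{\mathrm{DR}}(M).\tag{5}$$

Let $N_0$ be a $\mathcal D_S$-module, with ordinary de Rham complex $\mathrm{DR}_S(N_0)$. Over $U_q$ we have
$$\widetilde{\mathrm{DR}}(N_0(-\mu))\simeq\big(\tau^{-1}\mathrm{DR}_S(N_0)\big)(-\mu),\tag{6}$$
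where $\tau^{-1}\mathrm{DR}_S(N_0)$ has $\Lambda$-degree $0$. Indeed, $\partial/\partial\ell+c$ is bijective on $\mathbb C[\ell]$ if $c\neq0$, and is surjective with kernel $\mathbb C$ if $c=0$.

## 2. Proof of Theorem 1

### 2.1. Constructibility and perversity

**Lemma 2.1.** *If $M$ is regular, then $\Phi(M(\lambda))$ has regular holonomic cohomology for every $\lambda$, on a neighbourhood of $o$ independent of $\lambda$.*

*Proof.* Use induction on the largest dimension of a stratum meeting the support. We may assume that $M$ is elementary of type $Q$. The cokernel of $M\to M(-aq)$ is a finite extension of twists of $M/\chi^qM$, to which the induction applies. It thus suffices to treat $M(\lambda-aq)$, locally and for $a\gg0$.

By (3), $\Phi(M(\lambda-aq))$ is zero or a sum of shifts of $i_+\Phi_Q(N_0(-aq))$, for a lattice $N_0$ on $X_Q$. Lemma 1.1(a) finishes the proof. ∎

**Lemma 2.2.** *Let $M$ be regular. If all eigenvalues of $\theta_w$ on $M/IM$ have positive real part, then $\mathrm{DR}(M)$ vanishes on $X_Q$.*

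*Proof.* Let $\mathcal B$ be the algebraic local cohomology module of $\omega_Z$ along $Z_Q$. By Lemma 2.1 and the classical correspondence, the Verdier dual of $\mathrm{DR}(M)|_{X_Q}$ is, up to shift,
$$R\mathcal Hom_{\mathcal D_Z}(\Phi M,\mathcal B)=R\mathcal Hom_{\mathcal D_X}\big(M,R\mathcal Hom_{\mathcal O_Z}(\mathcal O_X,\mathcal B)\big).$$

The Euler field attached to $w$ acts diagonally on $\mathcal B$, with integer weights $\le0$. A graded free resolution of $R$ over $\mathbb C[z]$ shows that the same holds for $\theta_w$ on each $\mathcal Ext^l_{\mathcal O_Z}(\mathcal O_X,\mathcal B)$. Since $I$ raises weights, these modules are increasing unions of finite extensions of modules $N$ that are killed by $I$ and on which $\theta_w$ is a scalar $\le0$.

As $M$ is coherent, it suffices to prove that
$$R\mathcal Hom_{\mathcal D_X}(M,N)=R\mathcal Hom_{\mathcal D_X/I}(\mathcal O_X/I\otimes^LM,N)$$
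vanishes for such an $N$. By (1), (2) and Artin–Rees, the eigenvalues of $\theta_w$ on each $\mathcal Tor_l(\mathcal O_X/I,M)$ have positive real part. Since $\theta_w$ is central in $\mathcal D_X/I$, the vanishing follows. ∎

*Proof of Theorem 1(a) and (b).* Suppose first that $M$ is a module, and put $F=\widetilde{\mathrm{DR}}(M)$. Condition (C3) follows from (5), Lemma 2.1 and the classical correspondence.

Fix a face $Q$ and an element $\lambda$. By (1), Lemma 2.2 applies to $(I^bM)(\lambda)$ for $b\gg0$. Hence
$$F_\lambda\simeq\widetilde{\mathrm{DR}}(M/I^bM)_\lambda\quad\text{over }S.$$
By (1) and (6), this complex is a finite extension of complexes $L\otimes\tau^{-1}\mathrm{DR}_S(N_0)$. Here $L$ is a local system of rank one, and $N_0$ is a subquotient of a twist of $(M/IM)|_S$.

A Whitney stratification adapted to $(M/IM)(*q)$ is adapted to all these $N_0$. This proves (C1). It also proves that $s^{-1}F_\lambda[\dim S]$ is perverse.

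For (C2), let $V$ be a stalk of $F$ over $S$. By Lemma 2.2, the function $\operatorname{Re}w$ is bounded above on the degrees occurring in its cohomology. By (5) and (6), each cohomology group of $\mathbb C\otimes^L_{\mathbb C^{\log}}V$ is finite dimensional. The graded Nakayama lemma shows that the top cohomology of $V$ is finitely generated. Truncating and repeating proves (C2). (This also follows from [Ko].)

Part (a) for complexes follows by truncation. The functors $M\mapsto s^{-1}\widetilde{\mathrm{DR}}(M)_\lambda[\dim S]$ send modules to perverse sheaves, so they are t-exact. By (6), they do not all vanish on a nonzero elementary module. By Lemma 1.2 they therefore detect every nonzero cohomology module, which proves (b). ∎

### 2.2. Extension of morphisms after a bounded shift

The next lemma is an analogue of Deligne's formula for extending morphisms of coherent sheaves.

**Lemma 2.3.** *Let $F,G$ be constructible, let $p\in P$, and let $j:U_p\to X$. Near $o$, and for all large $a$,*
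$$E(F,G(-ap))\xrightarrow{\ \sim\ }E(F,G(*p))\xrightarrow{\ \sim\ }Rj_*j^{-1}E(F,G).$$

*Proof. First map.* For $c\in\mathbb R$, define a subset $\Omega_c$ of the étale space of $\Lambda$. Over $S_Q$, it consists of the degrees $\mu$ such that $\operatorname{Re}u(\mu)\le c$ for the primitive generator $u$ of every ray of $\sigma_Q$. This set is open, because passing to a more generic stratum removes rays. It is stable under subtraction of elements of $P$.

A module vanishing outside $\Omega_c$ is a quotient of a sum of modules $\mathbb C^{\log}(-\lambda)$, each extended by zero from an open subset of $X_{\log}$ on which $\lambda$ lies in $\Omega_c$. These modules again vanish outside $\Omega_c$. Taking resolutions, we see that $E(F,G')=0$ whenever the cohomology of $F$ vanishes outside $\Omega_c$ and that of the bounded complex $G'$ vanishes on $\Omega_c$.

By (C1) and (C2), the cohomology of $F$ does vanish outside some $\Omega_c$.

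Let $C$ be the cone of $t^p:G\to G(-p)$. Its cohomology stalks over $S_Q$ are finitely generated and killed by $t^{2p}$. Their degrees therefore lie in finitely many sets $\mu-Q'$, where $Q'\supset Q$ is a face not containing $p$. For each such $Q'$, some ray generator $u$ of $\sigma_Q$ vanishes on $Q'$ and satisfies $u(p)\ge1$.

There are finitely many strata, so we obtain a constant $c'$ with the following property. Every degree $\nu$ occurring in a cohomology stalk of $C$ satisfies $\operatorname{Re}u(\nu)\ge-c'$ for one of these $u$.

If $\mu\in\Omega_c$ and $a>c+c'$, then $\mu-ap$ fails all these inequalities. So $C(-ap)$ vanishes on $\Omega_c$ for all large $a$. The same then holds for the cone of $G(-ap)\to G(*p)$.

*Second map.* Let $G'$ be the cone of the map from $G(*p)$ to the derived direct image of $G|_{\tau^{-1}U_p}$. By (C3), $\Gamma_\lambda G'=0$ for all $\lambda$. We must show that $E(F,G')=0$.

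Consider the modules $\mathbb C^{\log}(-\lambda)\otimes\mathcal E$, extended by zero from $\tau^{-1}(V)$, where $V\subset X$ is open and $\mathcal E$ is a finite extension of constant sheaves. They are monodromic, and they have no derived morphisms to $G'$.

Every monodromic module is a quotient of a sum of them. Indeed, each element of a stalk lies in the image of a morphism from some $\mathcal E$ along a fibre of $\tau$, and this morphism extends to a neighbourhood because the fibre is compact. The kernel of the surjection is again monodromic. Resolving the cohomology modules of $F$ in this way gives the result. ∎

### 2.3. End of the proof

We prove Theorem 1(c) by induction on the largest dimension of a stratum meeting the support of $N$. The assertion is local. After dévissage and a twist, we may assume that $N$ is a regular lattice on $X_Q$. Put $\mathcal N=N(*q)$ and $j:U_q\to X$.

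**Step 1: reduction to $\mathcal N$.** By induction, the cone of $c(M,N(-aq))$ does not depend on $a$. The source of this map commutes with the colimit over $a$, because $M$ is coherent. The target does so by Lemma 2.3. It suffices to prove that $c(M,\mathcal N)$ is an isomorphism.

**Step 2: reduction to $U_q$.** By Lemma 2.3, the target of $c(M,\mathcal N)$ is the direct image of its restriction to $U_q$. The source is
$$R\mathcal Hom_{\mathcal D_{X_Q}(*q)[\theta_{\mathfrak t}]}\big((\mathcal O_X/I\otimes^LM)(*q),\mathcal N\big).$$
The first argument is bounded above. By (2) and Lemma 1.2, its cohomology modules are finite extensions of modules $\mathcal M_0(-\mu)$ with $\mathcal M_0$ regular meromorphic.

Such a module contributes zero if $\bar\mu\ne0$. Otherwise we may take $\mu=0$, and it contributes a finite sum of shifts of $R\mathcal Hom(\mathcal M_0,\mathcal N)$. By (4), the source is also the direct image of its restriction to $U_q$.

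**Step 3: the case of a stratum.** Work on $U_q$. By adjunction and (5), we may replace $X$ by $S$ with its induced idealized log structure, and $M$ by $\mathcal O_X/I\otimes^LM$. The ring of operators is now $\mathcal D_S[\theta_1,\dots,\theta_k]$, and $\mathbb C^{\log}=\mathbb C$.

By truncation and dévissage, we may take $M=M_0(-\mu)$ with $M_0$ a regular holonomic $\mathcal D_S$-module. If $\bar\mu\neq0$, both sides vanish. So assume $\mu=0$.

The module $N$ has a finite Koszul resolution by sums of copies of $N[\ell]=N\otimes\mathbb C[\ell_1,\dots,\ell_k]$, on which $\theta_l$ acts as $\partial/\partial\ell_l$. Hence it suffices to treat $N[\ell]$. By (6), the inclusion $N\subset N[\ell]$ gives a commutative square
$$\begin{array}{ccc}
R\mathcal Hom_{\mathcal D_S}(M,N)&\longrightarrow&R\mathcal Hom(\mathrm{DR}_SM,\mathrm{DR}_SN)\\
\downarrow&&\downarrow\\
R\mathcal Hom_{\mathcal D_S[\theta]}(M,N[\ell])&\longrightarrow&E(\tau^{-1}\mathrm{DR}_SM,\widetilde{\mathrm{DR}}\,N[\ell]).
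\end{array}$$
The left map is an isomorphism because the Koszul complex of $\theta$ on $N[\ell]$ resolves $N$. For the same reason, $\Gamma_0\widetilde{\mathrm{DR}}\,N[\ell]\simeq\mathrm{DR}_SN$, so the right map is an isomorphism by adjunction. The top map is an isomorphism by the classical correspondence. Hence so is the bottom map. ∎

## 3. Proof of Theorem 2

The proof rests on the following criterion. For normal crossing divisors it is related to the results on morphisms without slopes in [Ma] and on Alexander complexes in [S2] and [W2], which we do not use.

**Lemma 3.1.** *Suppose $K=\emptyset$. Let $\mathcal M$ be regular meromorphic, corresponding to a perverse sheaf $A$ on $j:U\to X$. Assume that for each face $Q$ there is a countable set $\Sigma_Q\subset\Lambda_{P/Q}$ with this property: if $\bar\lambda\notin\Sigma_Q$, then $Rj_*(A\otimes L_\lambda^{-1})$ has no nonzero perverse quotient supported on $S_Q$, over any open subset of $U_q$.*

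*Then every lattice of $\mathcal M$ is regular near $o$.*

We first deduce the theorem from this lemma.

### 3.1. The local case

Let $F$ be constructible on a chart. Consider the smallest set of faces, closed under passage to subfaces, such that $F$ vanishes near $o$ over all other strata. We use induction on this set. If it is empty there is nothing to prove. Otherwise let $Q$ be maximal in it, and put $S=S_Q$.

Over $U_q$, the complex $F$ is supported on $\tau^{-1}(S)$. If $p\in P\setminus Q$, then $U_{p+q}$ misses the support, so (C3) gives $F(*p)=0$ over $U_q$. By (C2), the stalks over $S$ are finite dimensional. By (C1), only finitely many degrees $\bar\lambda$ occur there.

Write $\tau^{-1}(S)=S\times T$, with $T$ a torus of dimension $k$. Let $s$ be a constant section, and let $j:S\to X_Q$. Consider the germs at $o$ of the perverse sheaves
$${}^pH^i(Rj_*s^{-1}F_{\bar\lambda}),\qquad i\in\mathbb Z,\ \bar\lambda\in\Lambda_{P/Q}.$$
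Let $e(F)$ be the total number of their composition factors that are not supported in $X_Q\setminus S$. This number is finite and invariant under twists. It vanishes exactly when $F$ vanishes over $S$ near $o$. We use a second induction, on $e(F)$.

**Step 1: a quotient over $U_q$.** After a twist, the degree $0$ occurs over $S$ and maximizes $\operatorname{Re}w$ among the degrees that occur. The subcomplex of degrees with $\operatorname{Re}w\le0$ is then quasi-isomorphic to $F|_{U_q}$. Projecting it to degree $0$ gives a morphism $F|_{U_q}\to F_0$, where $I$ acts by zero on $F_0$.

Let $d$ be the top perverse degree of $s^{-1}F_0$ near $o$. The group $\pi_1(T)$ acts unipotently on ${}^pH^d(s^{-1}F_0)$, so its coinvariants $A$ are nonzero near $o$. The complex $B=\Gamma_0F|_S$ is the Koszul complex of the monodromy on $s^{-1}F_0$. Its top perverse cohomology is therefore $A$, in degree $d+k$.

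Since $\tau^!=\tau^{-1}[k]$ over $S$, adjunction gives a morphism
$$\varphi:F|_{U_q}\longrightarrow\tau^{-1}A[-d].$$
On ${}^pH^d(s^{-1}F_0)$ it induces the surjection onto $A$.

**Step 2: a regular lattice.** For $\lambda\in\Lambda_Q$, the local system $L_\lambda$ descends to $S$, and (C3) gives
$$Rj_*(B\otimes L_\lambda^{-1})\simeq\varinjlim_a\Gamma_{\lambda-aq}F.$$
Let $Q'\subset Q$ be a face. By (C1) and (C2), only countably many degrees occur in $F$ over $S_{Q'}$. So this complex vanishes on $S_{Q'}$, unless the class of $\lambda$ in $\Lambda_{Q/Q'}$ belongs to a fixed countable set.

The functor $Rj_*$ is t-exact, since $S$ is the complement of a hypersurface in $X_Q$. Thus $Rj_*(A\otimes L_\lambda^{-1})$ is the top perverse cohomology of the complex above. A nonzero quotient supported on $S_{Q'}$ would give a nonzero morphism from that complex to one supported on $S_{Q'}$. This is impossible when the complex vanishes on $S_{Q'}$.

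Hence Lemma 3.1 applies to $A$ on the chart $X_Q$. It provides a regular lattice $N$ on $X_Q$ with $\mathrm{DR}_S(N)[\dim S]\simeq A$. The module $N$ is also regular as a $\mathcal D_X$-module.

**Step 3: extension of $\varphi$.** By (6), the constructible complex $G=\widetilde{\mathrm{DR}}(N)[\dim S-d]$ restricts to $\tau^{-1}A[-d]$ over $U_q$. By Lemma 2.3, $\varphi$ extends near $o$ to a morphism $F\to G(-aq)$.

Its fibre $F'$ is constructible, involves no new stratum, and satisfies $e(F')<e(F)$. By induction, $F'$ is in the essential image of $\widetilde{\mathrm{DR}}$ near $o$. By Theorem 1(c), that image is closed under cones. Hence it contains $F$ near $o$.

### 3.2. Gluing

Let $F$ now be constructible on all of $X$. Write $F\simeq\widetilde{\mathrm{DR}}(M_\alpha)$ on the members of an open cover. By the t-exactness proved in §2.1, the cohomology of all the $M_\alpha$ lies in one finite interval. We use induction on its length. Let $d$ be its upper end.

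Theorem 1(c) gives compatible isomorphisms between the $M_\alpha$ on overlaps. So the modules $H^d(M_\alpha)$ glue to a regular module $N$.

The complex $E(F,\widetilde{\mathrm{DR}}(N)[-d])$ is locally $R\mathcal Hom(M_\alpha,N[-d])$, so it has no cohomology sheaves in negative degrees. The local truncation morphisms therefore glue to a morphism $F\to\widetilde{\mathrm{DR}}(N)[-d]$. Its fibre is in the essential image by induction, and hence so is $F$.

The remaining assertions of Theorem 2 follow from Theorem 1. ∎

### 3.3. Proof of Lemma 3.1

Let $M$ be a lattice of $\mathcal M$, and fix a face $Q$. Let $\mathfrak m_\lambda\subset\mathbb C[\theta_{\mathfrak t}]$ be the ideal generated by the $\theta_v+v(\lambda)$, for $v\in\mathfrak t$. Put
$$C_\lambda=M/(IM+\mathfrak m_\lambda M).$$

**Claims.**

(a) *The module $C_\lambda(*q)$ is regular meromorphic on $X_Q$. It vanishes on $S$ if $\bar\lambda\notin\Sigma_Q$.*

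(b) *Near $o$, each $\theta_v$ with $v\in\mathfrak t$ is annihilated by a nonzero polynomial on $(M/IM)(*q)$.*

By (b), the module $(M/IM)(*q)$ is a finite extension of quotients of modules $C_\lambda(*q)$. By (a), it is then regular meromorphic. So the claims imply the lemma.

*Proof of (a).* After a twist, assume $\lambda=0$, and write $\mathfrak m=\mathfrak m_0$. We work near an arbitrary point. By Lemma 1.1(a), there is a lattice $M_1\supset M$ with $\Phi M_1\simeq\Phi\mathcal M$.

Put $N_b=M_1/I^bM_1$. By right exactness, $H^0\Phi N_b$ is a quotient of $\Phi\mathcal M$ supported on $X_Q$. By (3),
$$H^0\Phi N_b\simeq i_+H^0\Phi_Q(N_b/\mathfrak mN_b).$$
Hence $(N_b/\mathfrak mN_b)(*q)$ is regular meromorphic. If $0\notin\Sigma_Q$, it vanishes on $S$, by the hypothesis and the classical correspondence. Both conclusions pass to $(N_b/\mathfrak m^cN_b)(*q)$ for every $c$.

By Artin–Rees for $I$, the module $M/IM$ is a subquotient of $N_b$ for some $b$. By Artin–Rees for the central ideal $\mathfrak m$ of $\mathcal D_{X_Q}[\theta_{\mathfrak t}]$, the module $C_0$ is then a subquotient of $N_b/\mathfrak m^cN_b$ for some $c$. This proves (a).

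*Proof of (b).* Let $\theta_1,\dots,\theta_k$ be a basis of $\theta_{\mathfrak t}$, and let $N$ be any coherent $\mathcal D_{X_Q}[\theta_1,\dots,\theta_k]$-module. We first prove the following statement.

(†) *If no nonzero polynomial in $\theta_l$ kills $N(*q)$ near a point $x$, then for uncountably many $c\in\mathbb C$ the module $N/(\theta_l-c)N$ is nonzero somewhere on $S$.*

Let $\Delta$ be the trace on $X_Q$ of a small compact polydisc centred at $x$, so that $\mathcal O(\Delta)$ is noetherian. Choose a good filtration of $N$ over $\Delta$ in which the $\theta$'s have order $0$. The graded module $N^{\rm gr}$ is finitely generated over $\mathcal O(\Delta)[\xi,\theta]$, where $\xi$ denotes the symbols. Its $\mathbb C[\theta_l]$-torsion is therefore killed by a single nonzero polynomial $b$.

If $b(c)\ne0$, then $\theta_l-c$ is injective on $N^{\rm gr}$. Consequently
$$\operatorname{gr}\big(N/(\theta_l-c)N\big)=N^{\rm gr}/(\theta_l-c)N^{\rm gr}.$$
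It remains to show that $\theta_l$ takes uncountably many values on the part of the support of $N^{\rm gr}$ lying over $S$ and over the interior of $\Delta$.

If it does not, then $\theta_l$ is constant on each irreducible component of that part. Only finitely many components are relevant near $x$. So $b_1(\theta_l)\chi^q$ vanishes on the support near $x$, for some polynomial $b_1\ne0$. By the Nullstellensatz, a power of this operator kills the germ of $N^{\rm gr}$ at $x$. A higher power kills a finite set of generators of $N_x$, contrary to the hypothesis. This proves (†).

Now suppose that (b) fails, say for $\theta_1$. Apply (†) to $M/IM$. For uncountably many $c_1$, the quotient by $\theta_1-c_1$ is nonzero at some point of $S$.

At such a point, either (†) applies to $\theta_2$ on this quotient, or $\theta_2$ satisfies a polynomial equation there. In both cases some further quotient by $\theta_2-c_2$ is nonzero somewhere on $S$. Continuing through $\theta_k$, we find uncountably many $\bar\lambda$ with $C_\lambda|_S\neq0$. This contradicts (a). ∎

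**Remark 3.2.** Every *holonomic* lattice $M$ of a regular meromorphic module is regular in our sense. Indeed, the first half of Claim (a) holds for all lattices. If $M$ is holonomic, Bernstein's inequality and additivity of multiplicities show that, locally on $S$, only finitely many $C_\lambda$ are nonzero. The proof of Claim (b) then applies.

Together with Theorem 1(a) and (C3), this shows that the hypothesis of Lemma 3.1 is, near $o$, also necessary for a holonomic lattice to exist. It is therefore a topological criterion for the extension problem of [KT] in the regular case.

## References

[Ba] R. Bahloul, *Démonstration constructive de l'existence de polynômes de Bernstein-Sato pour plusieurs fonctions analytiques*, Compos. Math. 141 (2005).

[Bj] J.-E. Björk, *Analytic D-modules and applications*, Kluwer, 1993.

[De] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.

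[Gi] V. Ginsburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).

[Ka] M. Kashiwara, *The Riemann–Hilbert problem for holonomic systems*, Publ. RIMS 20 (1984).

[KN] K. Kato and C. Nakayama, *Log Betti cohomology, log étale cohomology, and log de Rham cohomology of log schemes over C*, Kodai Math. J. 22 (1999).

[Ko] C. Koppensteiner, *The de Rham functor for logarithmic D-modules*, Selecta Math. 26 (2020); arXiv:1904.07918.

[KT] C. Koppensteiner and M. Talpo, *Holonomic and perverse logarithmic D-modules*, Adv. Math. 346 (2019); arXiv:1802.00732.

[Ma] Ph. Maisonobe, *Cycles évanescents algébriques et topologiques par un morphisme sans pente*, J. Singul. 7 (2013).

[Me] Z. Mebkhout, *Une autre équivalence de catégories*, Compos. Math. 51 (1984).

[Og] A. Ogus, *On the logarithmic Riemann–Hilbert correspondence*, Doc. Math., Extra Volume Kato (2003), 655–724.

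[S1] C. Sabbah, *Proximité évanescente I, II*, Compos. Math. 62 and 64 (1987).

[S2] C. Sabbah, *Modules d'Alexander et D-modules*, Duke Math. J. 60 (1990).

[W1] L. Wu, *Characteristic cycles associated to holonomic D-modules*, arXiv:2011.14527.

[W2] L. Wu, *Riemann–Hilbert correspondence for Alexander complexes*, arXiv:2104.06941.

[W3] L. Wu, *Generalized nearby cycles via relative and logarithmic D-modules*, with an appendix by C. Sabbah, arXiv:2602.05314.

[WZ] L. Wu and P. Zhou, *Log D-modules and index theorems*, arXiv:1904.09276.
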